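\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Lcl}{L^{\mathrm{cl}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
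\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\title{The Lieb--Thirring Conjecture in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lieb--Thirring conjecture is the counterpart, for Schr\"odinger
operators, of P\'olya's conjecture that the Weyl term is a one-sided bound.
We prove it in all sufficiently high dimensions.  There is an integer
\(d_0\) such that, for \(d\ge d_0\), the negative eigenvalues \(E_j\) of
\(-\Delta-V\) on \(\R^d\) satisfy
\[
\sum_j|E_j|\le\frac1{(2\pi)^d}\iint\bigl(|\xi|^2-V(x)\bigr)_-\,dx\,d\xi
\]
for every potential \(V\).  Equivalently, the Thomas--Fermi functional is a
lower bound for the kinetic energy of fermions.  The bound persists when a
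fixed multiple of the von Weizs\"acker term is added.

The main step is a Weyl bound with a quadratic gradient error for
operator-valued potentials in one fixed dimension.  It rests on the fact that
two velocities which are not opposite point to the same side of some
hyperplane.  We apply this bound in a fixed number of coordinates along which
the density varies little.  The remaining coordinates produce a gradient gain
that does not decay with the dimension and absorbs the error.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

P\'olya's conjecture asks whether the phase-space volume, which describes the
spectrum of a domain asymptotically, also bounds it.  For balls the answer is
now known in every dimension and for both boundary conditions, by work of
Filonov--Levitin--Polterovich--Sher \cite{FLPS,FLPS2} and Li \cite{Li}.  Tang
and Wang \cite{TW1,TW2} have treated simply connected planar domains.  For
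sums of eigenvalues, the phase-space bound holds on every domain
\cite{Berezin,LiYau,Kroger}.  Lieb and Thirring \cite{LT} conjectured in 1976
that, when \(d\ge3\), the bound for sums survives if the Dirichlet wall is
replaced by an arbitrary potential.  To our knowledge, this has not been
proved in any dimension.  We prove it for all large \(d\).

Let \(\omega_d\) be the volume of the unit ball, and write
\[
\Lcl_{\nu,d}:=\frac{\Gamma(\nu+1)}{(4\pi)^{d/2}\Gamma(\nu+1+\frac d2)},
\qquad
\cT(\rho):=\frac{4\pi^2d}{d+2}\,\omega_d^{-2/d}\rho^{1+2/d},
\qquad
I(\rho):=\int|\nabla\sqrt\rho|^2 .
\]

\begin{theorem}[Kinetic energy inequality]
\label{thm:main}
There are absolute constants \(d_0\) and \(c_0>0\) with the following
property.  If \(d\ge d_0\), if \(u_1,\dots,u_k\in H^1(\R^d)\) are orthonormal
in \(L^2\), and if \(\rho=\sum_j|u_j|^2\), then
\[
\sum_{j=1}^k\int_{\R^d}|\nabla u_j|^2\ge\int_{\R^d}\cT(\rho)+c_0I(\rho).
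\]
\end{theorem}

\begin{corollary}[Lieb--Thirring conjecture in high dimensions]
\label{cor:LT}
For \(d\ge d_0\), \(\nu\ge1\), and \(0\le V\in L^{\nu+d/2}(\R^d)\),
\begin{equation}
\Tr(-\Delta-V)_-^\nu\le\Lcl_{\nu,d}\int_{\R^d}V^{\nu+d/2}.
\label{eq:LT}
\end{equation}
\end{corollary}

\begin{proof}
The Legendre transform of \(\cT\) is \(\Lcl_{1,d}V^{1+d/2}\).  Hence Theorem
\ref{thm:main}, applied to eigenfunctions, gives \(\nu=1\).  Integration in
the energy \cite{AL} gives \(\nu>1\).
\end{proof}

Inequality \eqref{eq:LT} fails for every \(\nu<1\) \cite{HR}, so the range of
exponents is optimal.  We do not compute \(d_0\), and the argument does not
reach \(d=3\).  Nor does it decide P\'olya's conjecture for the counting
function of a general domain.

The main ingredient is the following theorem, in which \(\tr\) and
\(|\cdot|_2\) denote the trace and the Hilbert--Schmidt norm on an auxiliary
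Hilbert space \(\mathcal H\).

\begin{theorem}[Weyl bound with a quadratic error]
\label{thm:weyl}
For every sufficiently large integer \(m\) there is a constant \(C=C(m)\)
with the following property.  Put \(p=1+m/2\).  Let \(A,B\) be functions on
\(\R^m\) whose values are nonnegative operators on \(\mathcal H\), with
\(\int\tr(A^p+B^p)<\infty\).  Then
\[
\Tr(-\Delta-B)_-\le\Lcl_{1,m}\int\tr B^p
+C\int\bigl|B^{p/2}-A^{p/2}\bigr|_2^2
+C\int\bigl|\nabla A^{m/4}\bigr|_2^2 .
\]
\end{theorem}

\subsection{Background and the obstruction}

Laptev and Weidl \cite{LW} proved \eqref{eq:LT} for \(\nu\ge3/2\) in every
dimension.  They treated some of the variables as part of an operator-valued
potential, extending Laptev's argument for product domains \cite{Laptev}, and
we use the same splitting.  For \(\nu=1\),
Frank--Hundertmark--Jex--Nam \cite{FHJN} obtained \eqref{eq:LT} with an extra
factor \(1.456\).  The recent sharp one-dimensional inequality for matrix
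potentials \cite{OpenAI}, combined with \cite{LW}, lowers the factor to
\(2/\sqrt3\).  This is the true excess on the line, so lifting the
one-dimensional constant can give no more.  See \cite{FLW} for the earlier
history.

Closest to Theorem \ref{thm:weyl} are the inequalities of Nam \cite{Nam} and
Seiringer--Solovej \cite{SS}.  They concern scalar potentials and approach
the semiclassical constant, but the coefficient of their gradient error
diverges as they do so.  The middle term in Theorem \ref{thm:weyl} is
modelled on the inequality of Frank--Lewin--Lieb--Seiringer \cite{FLLS} for
perturbations of a constant background.

For a slowly varying potential, the gap in \eqref{eq:LT} is only quadratic in
the gradient.  Thus neither a loss in the leading constant nor an error of
first order is admissible.  The difficulty is that a potential oscillating at
twice the Fermi momentum couples opposite velocities.  On the line this gives
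the logarithmic Peierls instability, which no quadratic error controls.  We
must exclude this effect in a rough and variable background.

\subsection{Strategy of the proof}

\paragraph{Gradient gain.}
Write \(x=(z,y)\in\R^m\times\R^{d-m}\), with \(m\) fixed.  Integrating out
\(z\) semiclassically leaves a Riesz mean of order \(p>2\) in \(y\).  At this
order we refine Stubbe's monotonicity argument \cite{HS,Stubbe} to gain a
multiple of \(I(\rho)\) that is independent of \(d\).

\paragraph{Choice of coordinates.}
Some \(m\) coordinates carry at most the fraction \(m/d\) of \(I(\rho)\).
After a regularization of \(\rho\), the error in Theorem \ref{thm:weyl} in
these coordinates is \(O(d^{-1/2})I(\rho)\).

\paragraph{One-way operators.}
Where the velocity has a positive component along a unit vector \(e\), the
symbol \(|\xi|^2-a\) is a positive multiple of a symbol that is linear in
\(e\cdot\xi\).  For the corresponding operator, a shift of energy is a gauge
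transformation.  Its negative part can therefore be computed locally, and the
excess energy of a state controls its density fluctuations.  This is the
mechanism behind bosonization \cite{ML}; related inequalities appear in
\cite{GL,Rumin}.  Nearly opposite pairs of velocities are handled by a
Whitney decomposition, as in bilinear restriction theory \cite{TVV}.  Each
piece costs a fixed power of the angle, which its volume repays when \(m\) is
large.

\subsection{Further consequences and organization}

Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from Theorem
\ref{thm:weyl}.  Section \ref{sec:common} sets up a symbolic calculus,
Section \ref{sec:oneway} proves the one-way estimates, and Section
\ref{sec:sum} sums them to prove Theorem \ref{thm:weyl}.  Section
\ref{sec:consequences} derives a P\'olya bound for potentials on product sets
and a Li--Yau inequality with a remainder.  No numerical computation is used.

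\section{Spectral reduction}
\label{sec:reduction}

In this section we assume Theorem \ref{thm:weyl} for one fixed \(m\ge8\).
Constants depend only on \(m\).  Let \(d=m+n\) and
\(\mathcal H=L^2(\R^n_y)\).  For nonnegative operator-valued functions of
\(z\), put
\[
\cP(A):=\Lcl_{1,m}\int\tr A^p,
\qquad
\cG(A):=\int|\nabla_zA^{m/4}|_2^2,
\qquad
\varrho_A:=p\Lcl_{1,m}A^{p-1}.
\]
Let \(\cP^*\) be the Legendre transform of \(\cP\) for the pairing
\(\langle A,\varrho\rangle=\int\tr A\varrho\), so that
\(\cP^*(\varrho_A)=(p-1)\cP(A)\).  The duality gap
\(\cB(B,A):=\cP(B)+\cP^*(\varrho_A)-\langle B,\varrho_A\rangle\) is convex in
\(B\) and satisfies
\begin{equation}
\cB(B,A)\asymp\int|B^{p/2}-A^{p/2}|_2^2
\asymp\int\tr(A^{p-2}+B^{p-2})(B-A)^2
\gtrsim\int\tr|B-A|^p .
\label{eq:gap}
\end{equation}
Indeed, expansion in eigenbases of \(A\) and \(B\) reduces the two
equivalences to scalar ones.  The last inequality is Jensen's inequality in
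an eigenbasis of \(B-A\).

\subsection{A sharp inequality with a gradient gain}

\begin{proposition}[Gradient gain]
\label{prop:gain}
There is \(\lambda>0\), depending only on \(p\), such that
\[
\Tr\bigl(-\Delta+\lambda(\dv Y+|Y|^2)-V\bigr)_-^p
\le\Lcl_{p,n}\int_{\R^n}V^{p+n/2}
\]
for all \(n\ge1\), \(V\ge0\), and \(Y\in C_c^\infty(\R^n;\R^n)\).
\end{proposition}

\begin{proof}
By approximation, we may take \(V\) continuous and work on a cube with
Dirichlet conditions.  Put \(U=\dv Y+|Y|^2\), and let \(E_j,\phi_j\) be the
eigenvalues and eigenfunctions of \(H_\alpha=\alpha(-\Delta+\lambda U)-V\).
The matrix elements of \(x\) and \(D=-i\nabla\) obey the commutator
identities
\[
|E_k-E_j|\,|x_{jk}|=2\alpha|D_{jk}|,
\qquad
\sum_k(E_k-E_j)|x_{jk}|^2=\alpha n .
\]
Let \(g(E)=pE_-^{p-1}\) and \(g_j=g(E_j)\), and let \(\bar g_{jk}\) be the
mean of \(g\) between \(E_j\) and \(E_k\).  Multiplying the second identity
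by \((E_j)_-^p\) and symmetrizing gives
\[
\frac n{2\alpha}\Tr(H_\alpha)_-^p=\sum_{j,k}|D_{jk}|^2\,\bar g_{jk}.
\]
Since \(p>2\), there is \(\lambda>0\) such that
\[
\tfrac12(g_j+g_k)-\bar g_{jk}\ge\lambda\bigl(\sqrt{g_j}-\sqrt{g_k}\bigr)^2 .
\]
If \(E_j<0\le E_k\), this follows from \(\bar g_{jk}\le g_j/p\).  If both
energies are negative, it follows from homogeneity and \(g''>0\).

Let \(\rho=\sum g_j|\phi_j|^2\).  Then \(\sqrt{\rho(x)}\) is the \(L^2\) norm
in \(h\) of the kernel \(\sqrt g(H_\alpha)(x,x+h)\).  Hence
\[
-\int U\rho\le I(\rho)\le\bigl\|[D,\sqrt g(H_\alpha)]\bigr\|_2^2
=\sum_{j,k}|D_{jk}|^2\bigl(\sqrt{g_j}-\sqrt{g_k}\bigr)^2 .
\]
Combining the last three displays, we obtain
\[
-\frac d{d\alpha}\Tr(H_\alpha)_-^p
=\sum_{j,k}g_j|D_{jk}|^2+\lambda\int U\rho
\ge\frac n{2\alpha}\Tr(H_\alpha)_-^p .
\]
Thus \(\alpha^{n/2}\Tr(H_\alpha)_-^p\) is nonincreasing.  As
\(\alpha\downarrow0\), the term \(\alpha\lambda U\) tends uniformly to zero,
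and Weyl's law identifies the limit as \(\Lcl_{p,n}\int V^{p+n/2}\).
\end{proof}

Let \(\varrho(z)\ge0\) have diagonal \(\rho(z,y)\).  Write
\(T_y(\varrho)=\int\tr(-\Delta_y\varrho)\,dz\), and split \(I=I_y+I_z\)
according to the variables.  Since \(\Lcl_{1,m}\Lcl_{p,n}=\Lcl_{1,d}\),
Proposition \ref{prop:gain} and the definition of \(\cP^*\) give
\[
T_y(\varrho)+\cP^*(\varrho)
\ge\int\bigl(V\rho-\Lcl_{1,d}V^{1+d/2}\bigr)
-\lambda\int(\dv_yY+|Y|^2)\rho .
\]
Optimizing in \(V\) and \(Y\) on each slice yields
\begin{equation}
T_y(\varrho)+\cP^*(\varrho)\ge\int\cT(\rho)+\lambda I_y(\rho).
\label{eq:slice}
\end{equation}

\subsection{The dual form of the Weyl bound}

From now on, \(u_j\) and \(\rho\) are as in Theorem \ref{thm:main}.  By
density we assume \(u_j\in C_c^\infty\).  Put
\(\varrho(z)=\sum_j|u_j(z,\cdot)\rangle\langle u_j(z,\cdot)|\) and
\(T_z=\sum_j\int|\nabla_zu_j|^2\).

\begin{lemma}
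\label{lem:dual}
There is \(c\in(0,1)\) such that, for all \(A_0,A_1\ge0\) with finite
\(\cP\),
\[
T_z\ge(1-c)\bigl(\langle A_1,\varrho\rangle-\cP(A_1)\bigr)
+c\,\cP^*(\varrho)-C\cB(A_1,A_0)-C\cG(A_0).
\]
\end{lemma}

\begin{proof}
Write \(\varrho=\varrho_{A_2}\), and let \(B=A_1+s(A_2-A_1)\) with
\(0<s\le1/2\).  Convexity gives \(\cB(B,A_2)\le(1-s)\cB(A_1,A_2)\).  By
\eqref{eq:gap},
\[
\cB(B,A_1)\le Cs^2\bigl(\cB(A_1,A_2)+\cB(B,A_2)\bigr)\le Cs^2\cB(A_1,A_2).
\]
Now use \(T_z\ge\langle B,\varrho\rangle-\Tr(-\Delta_z-B)_-\), Theorem
\ref{thm:weyl} with \(A=A_0\), and the triangle inequality.  They give
\[
T_z\ge\cP^*(\varrho)-(1-s+Cs^2)\cB(A_1,A_2)-C\cB(A_1,A_0)-C\cG(A_0).
\]
For small \(s\), this is the assertion with \(c=s/2\).
\end{proof}

\subsection{Regularizing the density}

Permute the coordinates so that \(I_z(\rho)\le\frac mdI(\rho)\), and put
\[
|\nabla f|_*^2:=|\nabla_yf|^2+\frac dm|\nabla_zf|^2,
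\qquad
I_*:=I_y+\frac dmI_z .
\]
Then \(I_*(\rho)\le2I(\rho)\).  For \(u\ge0\) and \(V=\cT'(u)\), define
\[
\cL(u):=\int\bigl(\cT(\rho)-V\rho+\Lcl_{1,d}V^{1+d/2}\bigr).
\]
The integrand is nonnegative, and its derivative in \(u\) is
\(\cT''(u)(u-\rho)\le2V/d\).  Where \(\rho\ge4u\), the integrand is at least
\(\int_{\rho/2}^\rho(\cT'(s)-V)\,ds\ge V\rho/(2d)\).

\begin{lemma}[Regularization]
\label{lem:regular}
For every \(K\ge1\) there is a bounded function \(u\), positive almost
everywhere, such that, with \(v=\log u\) and \(V=\cT'(u)\),
\begin{equation}
I_*(u)+K\cL(u)\le2I(\rho),
\qquad
\int\rho|\nabla v|_*^2\le CI(\rho).
\label{eq:regular}
\end{equation}
Moreover, for \(0<b\le\infty\) and real \(\phi\in H^1(\R^d)\),
\begin{equation}
\int_{\{u<b\}}\phi^2|\nabla v|_*^2
\le16\int|\nabla\phi|_*^2+\frac{16K}d\int_{\{u<b\}}V\phi^2 .
\label{eq:hardy}
\end{equation}
\end{lemma}

\begin{proof}
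Minimize \(I_*(u)+K\cL(u)\) over \(f=\sqrt u\).  Truncation at
\(\max\sqrt\rho\) increases neither term, so a bounded minimizer exists by
local weak compactness and Fatou's lemma.  Comparison with \(\rho\) gives the
first inequality in \eqref{eq:regular}.  Comparison with a small multiple of
\(\rho\) shows that \(u\not\equiv0\).

Upward variations give
\(\int\langle\nabla f,\nabla\zeta\rangle_*+\frac{2K}d\int Vf\zeta\ge0\) for
\(\zeta\ge0\).  Take \(\phi\in C_c^\infty\) and
\(\zeta=\phi^2\bigl((f+\eta)^{-1}-(\sqrt b+\eta)^{-1}\bigr)_+\).  By the
Cauchy--Schwarz inequality,
\[
\int_{\{u<b\}}\phi^2|\nabla\log(f+\eta)|_*^2
\le4\int|\nabla\phi|_*^2+\frac{4K}d\int_{\{u<b\}}V\phi^2 .
\]
Let \(\eta\downarrow0\).  Poincar\'e's inequality shows that \(u>0\) almost
everywhere and \(v\in H^1_{\mathrm{loc}}\), and \eqref{eq:hardy} follows.

Finally, take \(b=\infty\) and \(\phi=(\sqrt\rho-2f)_+\).  Then
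\(\rho\le2\phi^2+8u\) and \(\frac1d\int V\phi^2\le2\cL(u)\).  This gives the
second inequality in \eqref{eq:regular}.
\end{proof}

\subsection{Construction of the slice potentials}

\begin{proposition}
\label{prop:slices}
With \(E=CKd^{-1/2}I(\rho)\), there are \(A_0,A_1\ge0\) such that
\[
T_y(\varrho)+\langle A_1,\varrho\rangle-\cP(A_1)
\ge\int\cT(\rho)-\cL(u)-E,
\qquad
\cB(A_1,A_0)+\cG(A_0)\le E .
\]
\end{proposition}

\begin{proof}
For \(\ell\in\mathbb Z\), let \(v_\ell\) be the truncation of \(v\) to
\([(\ell-1)\sqrt d,(\ell+1)\sqrt d]\).  Set
\[
u_\ell=e^{v_\ell},\quad
V_\ell=\cT'(u_\ell),\quad
s_\ell=\cos\Bigl(\frac\pi2\Bigl(\frac{v_\ell}{\sqrt d}-\ell\Bigr)\Bigr),\quad
S_\ell(z)=\bigl(\Delta_y+V_\ell(z,\cdot)\bigr)_+ .
\]
Then \(\sum s_\ell^2=1\), \(\sum I_*(u_\ell)\le2I_*(u)\), and \(V_\ell=V\) on
\(\{s_\ell\ne0\}\).  This set has finite measure because \(\cL(u)<\infty\).

\medskip\noindent
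\emph{Diagonal bounds.}
Let \(t=t_\ell=d/(2\cT'(e^{\ell\sqrt d}))\).  The window has width
\(2\sqrt d\), so
\[
tV_\ell\le\frac d2+v_\ell-\ell\sqrt d+C,
\qquad
t|\nabla_zV_\ell|\le C|\nabla_zv_\ell|,
\qquad
e^{\ell\sqrt d}=\frac{(d/2)^{d/2}}{(4\pi t)^{d/2}\,\Gamma(1+\frac d2)} .
\]
The Feynman--Kac formula and Jensen's inequality give
\[
e^{t(\Delta_y+V_\ell)}(y,y)
\le(4\pi t)^{-n/2}\int_0^1\bigl(e^{s(1-s)t\Delta_y}e^{tV_\ell}\bigr)(y)\,ds .
\]
Using \(x_+^k\le Ct^{-k}e^{tx}\) and Stirling's formula, we obtain, for
\(1\le k\le p\),
\begin{equation}
S_\ell^k(y,y)\le C\sqrt d\;t^{m/2-k}\,\bar u_\ell,
\qquad
\bar u_\ell:=\int_0^1e^{s(1-s)t\Delta_y}u_\ell\,ds .
\label{eq:diagonal}
\end{equation}
The function \(\sqrt{\bar u_\ell}\) is a quadratic mean of Gaussian
translates of \(\sqrt{u_\ell}\).  Therefore
\[
I_*(\bar u_\ell)\le I_*(u_\ell),
\qquad
\int\bigl(\sqrt{\bar u_\ell}-\sqrt{u_\ell}\bigr)^2\le tI_y(u_\ell).
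\]
Apply \eqref{eq:hardy} with \(\phi=(\sqrt{\bar u_\ell}-\sqrt{u_\ell})_+\) and
\(b=e^{(\ell+1)\sqrt d}\).  On \(\{u<b\}\) we have \(V/d\le C/t\).  It
follows that
\begin{equation}
\sum_\ell\int\bar u_\ell|\nabla v_\ell|_*^2
\le CK\sum_\ell I_*(u_\ell)\le CKI(\rho).
\label{eq:window}
\end{equation}

\medskip\noindent
\emph{The duality gap.}
Define
\[
A_1=\sum_\ell s_\ell S_\ell s_\ell,
\qquad
A_0^{p-1}=\sum_\ell s_\ell S_\ell^{p-1}s_\ell,
\qquad
\mathcal R=\Lcl_{1,m}\sum_\ell\int\tr(s_\ell S_\ell^ps_\ell).
\]
Jensen's trace inequality \cite{HP} gives \(\cP(A_1)\le\mathcal R\) and
\(\cP^*(\varrho_{A_0})\le(p-1)\mathcal R\).  The IMS localization formula
gives
\begin{equation}
A_1\ge\Delta_y+V-q,
\qquad
q:=\sum_\ell|\nabla_ys_\ell|^2=\frac{\pi^2}{4d}|\nabla_yv|^2 .
\label{eq:ims}
\end{equation}
Together with \eqref{eq:diagonal} and \eqref{eq:window}, it also gives
\begin{equation}
\langle\Delta_y+V,\varrho_{A_0}\rangle
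=p\mathcal R-p\Lcl_{1,m}\sum_\ell\int S_\ell^{m/2}(y,y)|\nabla_ys_\ell|^2
\ge p\mathcal R-E .
\label{eq:trial}
\end{equation}
The same two estimates show that \(\langle q,\varrho_{A_0}\rangle\le E\).

By \eqref{eq:slice}, the left side of \eqref{eq:trial} is at most
\(\cP^*(\varrho_{A_0})+\Lcl_{1,d}\int V^{1+d/2}\).  Hence
\[
\cP(A_1)\le\mathcal R\le\Lcl_{1,d}\int V^{1+d/2}+E .
\]
This argument applies first to finite sums over \(\ell\), which shows that
\(\mathcal R\) is finite.  Since \(\int q\rho\le E\) by \eqref{eq:regular},
the first assertion follows from \eqref{eq:ims}, after the constant in \(E\)
is enlarged.  Moreover,
\(\cB(A_1,A_0)\le p\mathcal R-\langle A_1,\varrho_{A_0}\rangle\le2E\).

\medskip\noindent
\emph{The gradient.}
We have \(A_0^{m/4}=|X|\), where \(X\) is the column
\((S_\ell^{m/4}s_\ell)_\ell\).  The map \(X\mapsto|X|\) is
\(\sqrt2\)-Lipschitz in the Hilbert--Schmidt norm \cite{AY}.  For
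\(f(x)=x_+^{m/4}\) one has
\(|f(x)-f(x')|^2\le(f'(x)^2+f'(x')^2)|x-x'|^2\).  By the spectral theorem,
\[
|\nabla_zS_\ell^{m/4}|_2^2\le C\int S_\ell^{m/2-2}(y,y)|\nabla_zV_\ell|^2\,dy .
\]
Thus \eqref{eq:diagonal}, \eqref{eq:window}, and the factor \(d/m\) in
\(|\cdot|_*\) yield
\[
\cG(A_0)\le C\sqrt d\sum_\ell\int\bar u_\ell|\nabla_zv_\ell|^2
\le CKd^{-1/2}I(\rho).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Add \(T_y(\varrho)\) to the inequality of Lemma \ref{lem:dual}.  Use
Proposition \ref{prop:slices} in the part with weight \(1-c\), and
\eqref{eq:slice} in the part with weight \(c\).  For \(d\ge2m\) we have
\(I_y(\rho)\ge I(\rho)/2\).  Hence
\[
\sum_j\int|\nabla u_j|^2\ge\int\cT(\rho)
+\Bigl(\frac{c\lambda}2-\frac2K-\frac{CK}{\sqrt d}\Bigr)I(\rho).
\]
Choose \(K=d^{1/4}\).  For large \(d\), the bracket exceeds
\(c_0=c\lambda/4\).
\end{proof}

\section{Common estimates for the symbolic calculus}
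\label{sec:common}

It remains to prove Theorem \ref{thm:weyl}.  Multiplicative constants may
depend on \(m\).  The exponents \(N_0,N,N_1\) below are \emph{absolute}, and
\(m\) will be chosen large in terms of them.

\subsection{Periodization and dyadic scales}

We must bound \(\Tr(-\Delta-B)\gamma\) from below for finite-rank operators
\(0\le\gamma\le1\).  We may assume that \(\mathcal H\) is finite-dimensional,
and that \(B\), \(A^{m/4}\), and the functions in the range of \(\gamma\) are
smooth and compactly supported.  To see this, compress to a
finite-dimensional subspace, cut off using Hardy's inequality, and mollify.

Now repeat \(A,B,\gamma\) periodically, with a period larger than their
supports.  All traces, \(z\)-integrals, and Hilbert--Schmidt norms
\(\|\cdot\|_2\) will be taken per period cell.  A compactly supported Fourier
multiplier is then of trace class.  For a matrix-valued function \(r\), we
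write \(\|r\|_2^2=\int|r|_2^2\,dz\).

Choose smooth radial functions \(\varphi,\psi\ge0\) with
\(\varphi^2+\psi^2=1\), where \(\varphi=1\) for \(|\xi|\le1\) and
\(\varphi=0\) for \(|\xi|\ge2\).  Put
\[
\varphi_j=\varphi(2^{-j}\cdot),\qquad
\psi_j=\psi(2^{-j}\cdot),\qquad
\chi_j=\varphi_j\psi_{j-1},
\]
so that \(\chi_j^2=\varphi_j^2-\varphi_{j-1}^2\).  An absolute integer
\(J\ge6\) will be fixed in Section \ref{sec:sum}.  Let
\(\Theta(a)=\min(a,4^{J+8})^{m/2}\), and define
\[
\eps_j^2:=2^{jm}\|\nabla\Theta(4^{-j}A)\|_2^2 .
\]
A scalar inequality between squared increments of functions passes to the
Hilbert--Schmidt norms of their increments on matrices.  Since
\(\sum_j2^{jm}|\partial_a\Theta(4^{-j}a)|^2\le C|\partial_aa^{m/4}|^2\), we
obtain
\begin{equation}
\sum_j\eps_j^2\le C\cG,\qquad\cG:=\cG(A).
\label{eq:eps}
\end{equation}

We state most estimates at scale \(0\).  Their versions at scale \(j\) follow
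from the substitution \((a,\xi)\mapsto(4^{-j}a,2^{-j}\xi)\).  A
\emph{profile} is a function \(F\) on \([0,\infty)\) with
\[
\|F\|:=\sup|F|+\sup\frac{|F(a)-F(a')|}{|\Theta(a)-\Theta(a')|}<\infty .
\]
We write \(F\) for \(F(A(z))\), and \(b\) for the multiplier \(b(D)\).
Profiles satisfy
\begin{equation}
\|\nabla F\|_2\le\|F\|\eps_0,
\qquad
\int\tr F_1\nabla F_2\,dz=0 .
\label{eq:profile}
\end{equation}
The second identity holds because the integrand is the gradient of the trace
of a function of \(A\).

Suppose that \(\sigma(a,\xi)\) is smooth and that \(\partial_a\sigma\)
vanishes for \(a\) outside a fixed compact subset of \((0,4^{J+8})\).  A
Fourier series in the single variable \(a\) gives
\begin{equation}
\sigma=\sum_nF_n(a)b_n(\xi),
\qquad
\sum_n\|F_n\|\|b_n\|_{C^k}\le C\|\sigma\|_{C^{k+4}} .
\label{eq:expand}
\end{equation}
We use left quantization and the classical trace,
\[
\Op(\sigma)=\sum_nF_nb_n,
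\qquad
\cl(\sigma)=(2\pi)^{-m}\iint\tr\sigma(A(z),\xi)\,dz\,d\xi .
\]

\subsection{Reordering against the state}

For a matrix-valued function \(r\), let \(R(r,\mu)\) be the operator obtained
from multiplication by \(r\) by inserting the factor \(\mu(\xi,\xi')\) in its
Fourier kernel.  Thus \(R(r,b\otimes b')=b\,r\,b'\).  Put
\[
\cN_\mu(a)=(2\pi)^{-m}\int_{|\xi|^2<a}\mu(\xi,\xi)\,d\xi,
\qquad
\Lambda(r,\mu)=\Tr\bigl(R(r,\mu)\gamma\bigr)-\int\tr r\,\cN_\mu(A).
\]
This is the deviation of a local observable from its classical value.  With
the integer \(N\) fixed in Lemma \ref{lem:trace}, define
\begin{align*}
\cD_j&:=2^{-j(m/2-1)}\sup|\Lambda(r,\mu)|,\\
\cO_j&:=4^j\sup\bigl|\Tr\bigl((1-\varphi_{j+4})\,F(4^{-j}A)\,b\,\gamma\bigr)\bigr|,\\
\delta_j&:=\eps_j^2+\eps_j\cD_j+\cO_j .
\end{align*}
In the suprema, \(\|r\|_2\le1\) and \(\|F\|\le1\).  The function \(\mu\) is
supported in \(|\xi|,|\xi'|\le2^{j+5}\), and \(b\) in \(|\xi|\le2^{j+3}\).
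Their derivatives of order \(k\le N\) are bounded by \(2^{-jk}\).  Our
qualitative assumptions make \(\sum(\cD_j^2+\cO_j)\) finite.  These quantities
will be estimated at the end by absorption.

\begin{lemma}[Reordering]
\label{lem:reorder}
Let \(X\) be a product of profiles \(F_i\) and fixed Schwartz multipliers,
and let \(\sigma\) be the product of their symbols.  If \(b,b'\) are
supported in \(|\xi|\le8\), then
\[
\bigl|\Tr(bXb'\gamma)-\Tr(\Op(b\sigma b')\gamma)\bigr|
\le C\|b\|_{C^{N+1}}\|b'\|_{C^N}\prod_i\|F_i\|\;\delta_0 .
\]
\end{lemma}

\begin{proof}
Normalize all the norms to one, and write \(\sigma=F(a)c(\xi)\).  Expand each
Schwartz multiplier in translations.  Then \(X-Fc\) is an average, with a
rapidly decreasing weight, of operators \(r_he^{ih_0\cdot D}\), where
\[
r_h(z)=\prod_iF_i(A(z+h_i))-F(A(z)).
\]
By \eqref{eq:profile}, \(\|r_h\|_2\le C|h|\eps_0\).  For any profile
\(\tilde F\), \eqref{eq:profile} also gives
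\[
\int\tr\tilde F\,\bigl(F_i(\cdot+h_i)-F_i\bigr)
=\int_0^1\!\!\int\tr\bigl(\tilde F-\tilde F(\cdot+sh_i)\bigr)\,
h_i\cdot\nabla F_i(\cdot+sh_i)\,dz\,ds .
\]
Expanding the product, we obtain
\(|\int\tr r_h\tilde F|\le C|h|^2\|\tilde F\|\eps_0^2\).  The functions
\(\cN_\mu\) at scale \(0\) are profiles of bounded norm.  Therefore
\(|\Tr(b(X-Fc)b'\gamma)|\le C(\eps_0\cD_0+\eps_0^2)\).

It remains to treat
\([b,F]cb'=\varphi_4[b,F]cb'-(1-\varphi_4)Fbcb'\).  The last term contributes
at most \(C\cO_0\).  Taylor's formula for \(b(\xi)-b(\xi')\) writes the other
as \(\sum_lR(\partial_lF,\mu_l)\), with \(\|\mu_l\|_{C^N}\le C\).  Its
classical value vanishes by \eqref{eq:profile}, so it contributes at most
\(C\eps_0\cD_0\).
\end{proof}

\subsection{One-way operators}

Let \(\Phi\) be smooth and nonincreasing, equal to \(1\) on \([0,1]\) and to
\(0\) on \([2,\infty)\).  Put
\[
\underline a_j=a\,\Phi(4^{-j}a),\qquad
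\overline a_j=\int_0^a\Phi(4^{-j}s)\,ds,\qquad
a_j^\circ=\overline a_{j+J}-\underline a_{j-J},
\]
and
\[
h=|\xi|^2-a,\qquad h_j=|\xi|^2-a_j^\circ .
\]
For \(2^{j-3}\le|\xi|\le2^{j+3}\), the symbols \(h\) and \(h_j\) have the
same sign and agree near their common zero set.

Fix a unit vector \(e\) and \(0<\theta\le1/10\), and write
\(\xi=\xi_1e+\xi_\perp\).  Let \(\varkappa(x)\) be smooth and nondecreasing,
zero for \(x\le0\), and equal to \(\sqrt x\) for \(x\ge\theta^2/4\).  We
choose it by rescaling one fixed function.  Define
\[
\kappa=\varkappa(a_0^\circ-|\xi_\perp|^2),\qquad
\hh=\xi_1-\kappa,\qquad
\HH=e\cdot D-\re\Op(\kappa).
\]
On the set
\[
U_{e,\theta}:=\{1/4\le|\xi|\le4,\ \xi_1\ge\theta\},
\]
the ratio \(\hh/h_0\) is smooth and positive.  Indeed, it equals
\((\xi_1+\kappa)^{-1}\) when \(\kappa\ge\theta/2\), while
\(h_0\ge\theta^2/2\) otherwise.  Each of its derivatives is bounded by a
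constant times an absolute power of \(1/\theta\).

The maps \(\alpha_\eta(X)=e^{-i\eta e\cdot z}Xe^{i\eta e\cdot z}\) preserve
periodicity and the trace.  Let \(\partial\) be their generator; it acts on
symbols as \(\partial/\partial\xi_1\).  Since \(\kappa\) does not depend on
\(\xi_1\),
\begin{equation}
\alpha_\eta(\HH)=\HH+\eta .
\label{eq:covariance}
\end{equation}
On Hilbert--Schmidt operators, let \(\omega\) and \(\omega'\) denote left and
right multiplication by \(\HH\).  They commute, and we set
\(M^<:=\mathbf 1_{\{\omega+\omega'<0\}}M\).

Call a multiplier \emph{short} if it is supported in \(|\xi|\le32\).  A
\emph{word} is a product of boundedly many profiles and multipliers, at least
one of them short.  Its symbol is the product of their symbols.  We also
allow sums of words as in \eqref{eq:expand}.

\begin{lemma}[Traces of one-way operators]
\label{lem:trace}
There is an absolute integer \(N\) for which the following hold.
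\begin{enumerate}
\item[(a)] If \(G\) is a word with symbol \(g\) whose leftmost factor is
short, then
\[
\bigl|\Tr(G^*\HH_-G)-\cl(|g|^2\hh_-)\bigr|\le C\theta^{-N}\eps_0^2 .
\]
The constant is quadratic in the norm of each profile and in the \(C^N\) norm
of each multiplier.
\item[(b)] Let \(\theta=1/10\), and let \(\chi\) be a fixed smooth real
function supported in \(U_{e,\theta}\).  If \(\|\mu\|_{C^N}\le1\) and
\(\chi(\xi)=\chi(\xi')=1\) on \(\supp\mu\), then
\[
\Bigl|\Tr\bigl(R(r,\mu)(\chi^2)^<\bigr)-\int\tr r\,\cN_\mu(A)\Bigr|
\le C\eps_0\|r\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent\emph{Null operators.}
Call \(Q\) \emph{null} if \(\|Q\|_2\le C\eps_0\) and
\(|\Tr(QFb)|\le C\eps_0^2\|F\|\|b\|_{C^2}\) for every profile \(F\) and every
short \(b\).  Suppose that \(b\) is short and that \(b'\) has bounded first
and second derivatives.  Plancherel's theorem gives
\(\|[b',F]b\|_2+\|[b,F]\|_2\le C\eps_0\).  With normalized Fourier
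coefficients,
\[
\Tr(F_1[b',F_2]b)
=(2\pi)^{-m}\sum_q\tr\bigl(\hat F_1(-q)\hat F_2(q)\bigr)
\int\bigl(b'(\xi+q)-b'(\xi)\bigr)b(\xi)\,d\xi .
\]
The integral is linear in \(q\) up to \(O(|q|^2)\).  By \eqref{eq:profile},
the linear part contributes zero and the rest is \(O(\eps_0^2)\).

In a trace that already contains a factor of Hilbert--Schmidt norm
\(O(\eps_0)\), commuting a profile with a short multiplier costs
\(O(\eps_0^2)\).  Hence \([b',F]b\) and \([b,F]\) are null.  For the same
reason, null operators remain null when multiplied on either side by a
profile or by a bounded \(C^2\) multiplier.  Thus every word differs from the
quantization of its symbol by a null operator.  The trace of a product of two
words is classical up to \(O(\eps_0^2)\).

\medskip\noindent
\emph{Propagation.}
The operator \(Q_s=\HH\Op(e^{is\hh}g)-\Op(\hh e^{is\hh}g)\) is null.  By
\eqref{eq:expand}, its constants are at most an absolute power of
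\(\langle s\rangle/\theta\).  Duhamel's formula reads
\begin{equation}
e^{i\tau\HH}\Op(g)=\Op(e^{i\tau\hh}g)
+i\int_0^\tau e^{i(\tau-s)\HH}Q_s\,ds .
\label{eq:duhamel}
\end{equation}
In particular, a word multiplied on either side by \(e^{i\tau\HH}\) is a word
up to \(O(\eps_0)\) in Hilbert--Schmidt norm.  Its trace against a null
operator is therefore \(O(\eps_0^2)\).  Applying \eqref{eq:duhamel} once
more, we find that for words \(G_1,G_2\) with symbols \(g_1,g_2\), the
difference
\[
Z(\tau):=\Tr(G_2e^{i\tau\HH}G_1)-\cl(g_1g_2e^{i\tau\hh})
\]
satisfies \(|Z(\tau)|\le C(\langle\tau\rangle/\theta)^{N_0}\eps_0^2\), with
\(N_0\) absolute.

By \eqref{eq:covariance}, \(\partial e^{i\tau\HH}=i\tau e^{i\tau\HH}\).  Also
\(\Tr\partial X=0\) and \(\cl(\partial\sigma)=0\).  Thus \(\tau Z(\tau)\) is
a sum of two expressions of the same kind, with \(G_1\) or \(G_2\)
differentiated.  Repeating this \(N_0\) times removes the growth in \(\tau\).

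Take \(G_1=G\) and \(G_2=G^*\).  Since \(\HH G\) is a sum of words,
\(Z''\) obeys a bound of the same type for \(|\tau|\le1\).  Part (a) now
follows from
\[
x_-=\frac1\pi\int_0^\infty\frac{1-\cos\tau x}{\tau^2}\,d\tau-\frac x2 .
\]

For (b), let \(R=R(r,\mu)\), so that \(\|R\|_2\le C\|r\|_2\).  In the Fourier
expression for \(\Tr(RFb)\), replacing \(\mu(\xi,\xi+q)\) by \(\mu(\xi,\xi)\)
costs \(O(\eps_0\|r\|_2)\).  By \eqref{eq:duhamel}, the difference
\[
\Tr\bigl(Re^{i\tau\HH}\chi^2e^{i\tau\HH}\bigr)
-(2\pi)^{-m}\iint\mu(\xi,\xi)\tr\bigl(r\,e^{2i\tau\hh}\bigr)\,dz\,d\xi
\]
and its derivative are therefore at most \(C\eps_0\|r\|_2\) times an absolute
power of \(\langle\tau\rangle\).  Integration by parts with \(\partial\)
improves the bound on the difference to
\(C\langle\tau\rangle^{-1}\eps_0\|r\|_2\), if \(N\) is large enough.  Now use
\[
\mathbf 1_{\{x<0\}}=\frac12-\frac1\pi\int_0^\infty\frac{\sin\tau x}\tau\,d\tau
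\qquad(x\ne0).
\]
The value at \(x=0\) is immaterial, since \eqref{eq:covariance} excludes
eigenvalues of \(\HH\) and of \(\omega+\omega'\).  Finally, \(\hh\) and \(h\)
have the same sign on \(\supp\chi\).
\end{proof}

\section{One-way estimates}
\label{sec:oneway}

\subsection{Localized excess energies}

For a real symbol \(\sigma\), put
\[
\cX[\sigma]:=\re\Tr(\Op(\sigma)\gamma)-\cl(\sigma\mathbf 1_{\{h<0\}}),
\qquad
\cX_j:=\cX[\chi_j^2h_j].
\]
Notice that
\begin{equation}
\cX[h]=\Tr(-\Delta-A)\gamma+\cP(A).
\label{eq:total}
\end{equation}

\begin{lemma}[Approximate positivity]
\label{lem:positive}
Let \(g\) range over a bounded set of smooth real symbols.  Let \(F\) be a
real profile and \(b\) a real multiplier, with \(\|F\|\) and
\(\|b\|_{C^{N+1}}\) bounded.  Then
\[
\cX[F^2b^2g^2\chi_0^2h_0]\ge-C\delta_0 .
\]
\end{lemma}

\begin{proof}
Write \(\chi_0^2\) as a finite sum of squares \(\zeta^2\), where each
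\(\zeta\) is smooth and supported in some \(U_{e,1/10}\).  For one such term,
let
\[
G=\varphi_3\,\Op\bigl(g\zeta\sqrt{h_0/\hh}\,\bigr)\,F\,b\varphi_2 .
\]
Since \(0\le\gamma\le1\), we have
\(\Tr(G^*\HH G\gamma)\ge-\Tr(G^*\HH_-G)\).  Apply Lemma \ref{lem:reorder} to
the left side and Lemma \ref{lem:trace}(a) to the right side.
\end{proof}

In particular, for a large constant \(C_1\), we have
\(\cX_j+C_1\delta_j\ge\delta_j\) for all \(j\).  Set
\[
\cZ_j:=\sum_{|i-j|\le2}(\cX_i+C_1\delta_i),
\qquad
\cZ:=\sum_j\cZ_j<\infty .
\]
We record two consequences of Lemma \ref{lem:positive}.

First, let \(P_j=\Phi(4^{3-j}A)\), and let \(b\) be real and uniformly smooth
at scale \(j\), with \(|b|\le1\).  On the support of
\(\Phi(4^{3-j}a)\chi_j\) we have \(h_j\ge4^j/5\).  Use the lemma with
\(g^2=10-4^j\Phi(4^{3-j}a)^2b^2/h_j\) on \(\supp\chi_j\), and then Lemma
\ref{lem:reorder}.  If \(C_1\) is large enough, this gives
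\begin{equation}
4^j\|P_jb\chi_j\gamma^{1/2}\|_2^2\le10\,\cZ_j .
\label{eq:empty}
\end{equation}

Second, if \(\beta\) is a real symbol supported in \(1/4\le|\xi|\le4\), then
\begin{equation}
|\cX[\beta h_0]|\le C\|\beta\|_{C^{N+5}}\cZ_0 .
\label{eq:compare}
\end{equation}
Indeed, let \(F\) and \(b\) be real, with \(\|F\|,\|b\|_{C^{N+1}}\le1\).  The
lemma applies to each of the four weights \((2\pm F)(2\pm b)\).  Adding them
in pairs gives \(|\cX[Fb\chi_0^2h_0]|\le4\cX_0+C\delta_0\).  Now write
\(\beta h_0=\sum_{|i|\le2}(\beta h_0/h_i)\chi_i^2h_i\) and use
\eqref{eq:expand}.

\begin{corollary}[One-way excess energy]
\label{cor:excess}
Let \(0\le\chi\le1\) be supported in \(U_{e,\theta}\), with derivatives of
order \(k\) bounded by \(C_k\theta^{-k}\).  Then, with \(N_1\) absolute,
\[
\cE(\chi):=\Tr(\chi\HH\chi\gamma)+\Tr(\chi\HH_-\chi)
\le C\theta^{-N_1}\cZ_0 .
\]
At scale \(j\), the bound is \(C\theta^{-N_1}2^{-j}\cZ_j\).
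\end{corollary}

\begin{proof}
Expand \(\kappa=\sum F_nb_n\), and apply Lemma \ref{lem:reorder} with
\(b=\chi\), \(X=F_n\), and \(b'=b_n\chi\).  Together with Lemma
\ref{lem:trace}(a), this gives
\(\cE(\chi)=\cX[\chi^2\hh]+O(\theta^{-N_1}\delta_0)\).  Then use
\eqref{eq:compare} with \(\beta=\chi^2\hh/h_0\).  The number of derivatives
used does not depend on \(m\).
\end{proof}

\subsection{An exact fluctuation inequality}

\begin{lemma}
\label{lem:exact}
Let \(\HH\) be a periodic self-adjoint operator satisfying
\eqref{eq:covariance}.  Let \(0\le\Gamma\le M\le1\) with \(\Tr M<\infty\),
and put \(\cE=\Tr\HH_+\Gamma+\Tr\HH_-(M-\Gamma)\).  Then, for every \(s>0\),
\[
|\Tr R(\Gamma-M^<)|^2
\le C\cE\,\bigl(s^{-1}\|R\|_2^2+s\|\partial R\|_2^2\bigr).
\]
\end{lemma}

\begin{proof}
We have
\((s^{-1}-s\partial^2)^{-1}=\frac12\int e^{-|\eta|/s}\alpha_\eta\,d\eta\).
Split \(\Gamma-M^<\) into four blocks according to the signs of \(\omega\)
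and \(\omega'\).  By the Cauchy--Schwarz inequality, it suffices to show that
each block \(Y\) satisfies
\[
\int_0^\infty|\Tr(Y^*\alpha_\eta Y)|\,d\eta\le2\cE .
\]

The block \(\omega,\omega'>0\) is a compression of \(\Gamma\).  Hence
\(0\le\alpha_{-\eta}Y\le\mathbf 1_{\{\HH>\eta\}}\), and the integral is at
most
\(\int_0^\infty\Tr(Y\mathbf 1_{\{\HH>\eta\}})\,d\eta=\Tr\HH_+\Gamma\).  The
block \(\omega,\omega'<0\) is a compression of \(\Gamma-M\) and is treated in
the same way.

Consider the block \(\omega>0>\omega'\).  The spectral supports of \(Y\) and
\(\alpha_\eta Y\) meet only where \(\omega-\omega'>\eta\), and \(\alpha_\eta\)
commutes with \(\omega-\omega'\).  The integral is therefore at most
\(\|(\omega-\omega')^{1/2}Y\|_2^2\).  Where \(\omega\ge|\omega'|\), the
operator \(Y\) agrees with \(\Gamma\); elsewhere it agrees with
\(\Gamma-M\).  Thus
\[
\|(\omega-\omega')^{1/2}Y\|_2^2
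\le2\|\HH_+^{1/2}\Gamma\|_2^2+2\|(M-\Gamma)\HH_-^{1/2}\|_2^2\le2\cE .
\]
The last block is the adjoint of this one.
\end{proof}

\subsection{Pairs of frequencies}

\begin{proposition}[Bilinear estimate]
\label{prop:pair}
Assume \(m\ge N_1+8\) and \(j\le i\).  Let \(\mu\) be supported in
\(\supp\chi_i\times\supp\chi_j\), or in the transposed set, with derivatives
of order \(k\le N\) bounded by \(2^{-jk}\).  Then
\[
|\Lambda(r,\mu)|\le C\,2^{j(m/2-1)}\|r\|_2\,(\cZ_i+\cZ_j)^{1/2}.
\]
\end{proposition}

\begin{proof}
Rescale so that \(j=0\).  Taking adjoints if necessary, assume that \(\xi'\)
is the variable in \(\supp\chi_0\).  Cut each annulus into boundedly many
pieces of small relative diameter.  There are two cases.

\medskip\noindent
\emph{Neighboring pieces.}
Here one cutoff \(\chi\), supported in some \(U_{e,1/10}\), equals one on
both pieces.  Apply Lemma \ref{lem:exact} with \(\Gamma=\chi\gamma\chi\),
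\(M=\chi^2\), \(R=R(r,\mu)\), and \(s=1\).  Corollary \ref{cor:excess},
Lemma \ref{lem:trace}(b), and \(\eps_0^2\le\cZ_0\) give the claim.

\medskip\noindent
\emph{Separated pieces.}
Here the pieces have disjoint neighborhoods, and \(\cN_\mu=0\).  Decompose
\(\mu=\sum_\vartheta\mu_\vartheta\) smoothly, according to the dyadic size
\(\vartheta\) of the angle between \(\xi\) and \(-\xi'\).  Let \(\zeta\) be a
smooth step from \(0\) on \((-\infty,4]\) to \(1\) on \([8,\infty)\).  With
\(\theta=c\vartheta\) and \(c\) small, put
\[
k_e(\xi,\xi')=\zeta\Bigl(\frac{e\cdot\xi}{\theta|\xi|}\Bigr)
\zeta\Bigl(\frac{e\cdot\xi'}{\theta|\xi'|}\Bigr),
\qquad
k=\int_{S^{m-1}}k_e\,de .
\]
On \(\supp\mu_\vartheta\), the hemispheres \(e\cdot\xi>0\) and
\(e\cdot\xi'>0\) meet in a wedge of angle comparable to \(\vartheta\).  Hence
\(k\ge c'\vartheta\) there, and
\[
\mu_\vartheta=\int\mu_{\vartheta,e}\,de,
\qquad
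\mu_{\vartheta,e}:=\mu_\vartheta k_e/k,
\qquad
\|\mu_{\vartheta,e}\|_{C^1}\le C\vartheta^{-3}.
\]
For fixed \(q=\xi-\xi'\), the vector \(-\xi'\) lies within an angle
\(C\vartheta\) of \(q\).  Thus \(\xi'\) ranges over a set of volume at most
\(C\vartheta^{m-1}\).  For \(R=R(r,\mu_{\vartheta,e})\), Plancherel's theorem
gives
\[
\|R\|_2+\|\partial R\|_2\le C\vartheta^{(m-1)/2-3}\|r\|_2 .
\]

Choose cutoffs \(\chi\) and \(\chi'\) as in Corollary \ref{cor:excess}, at
scales \(i\) and \(0\), for the same \(e\) and \(\theta\).  We may take them
with disjoint supports and with \(\chi(\xi)=\chi'(\xi')=1\) on
\(\supp\mu_{\vartheta,e}\).  The direct sum of the two one-way operators
satisfies \eqref{eq:covariance}.  Let \(G\) be the column \((\chi,\chi')\),
and apply Lemma \ref{lem:exact} with \(\Gamma=G\gamma G^*\) and \(M=GG^*\),
placing \(R\) in an off-diagonal entry.

Since \(\chi\chi'=0\), the operator \(M^<\) is block diagonal and does not
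contribute.  Moreover, \(\cE=\cE(\chi)+\cE(\chi')\).  Therefore
\[
|\Tr R\gamma|\le C\vartheta^{(m-7-N_1)/2}\|r\|_2\,(\cZ_i+\cZ_0)^{1/2}.
\]
The exponent is positive.  Integration in \(e\) and summation in
\(\vartheta\) complete the proof.
\end{proof}

\section{Summation over scales}
\label{sec:sum}

From now on, \(m\ge N_1+8\).

\subsection{The error terms}

\begin{lemma}
\label{lem:errors}
One has \(\sum_k\delta_k\le C\bigl(\cG+\sqrt{\cG\cZ}\,\bigr)\).
\end{lemma}

\begin{proof}
Insert \(\sum\chi_i^2\) in both frequency variables in the definition of
\(\cD_k\).  Proposition \ref{prop:pair} gives
\[
\cD_k\le C\sum_{j\le i\le k+6}2^{(j-k)(m/2-1)}(\cZ_i+\cZ_j)^{1/2}.
\]
Hence \(\sum\cD_k^2\le C\cZ\).

In \(\cO_k\), subtracting a constant from \(F\) changes nothing, so we may
assume that \(F(a)=0\) for \(a\ge4^{J+8}\).  Write \(f=F(4^{-k}A)\).  By the
frequency supports, we may replace \(f\) by \(r=f-\varphi_k(D)f\), where the
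multiplier is applied to the function \(f\).  We have
\[
\|r\|_2\le C2^{-k-km/2}\eps_k,
\qquad
\|(1-P_i)r\|_2\le C2^{-k-im/2}(\eps_i+\eps_k)\quad(i\ge k).
\]
The second bound follows from the first when \(i-k\) is bounded.  For larger
\(i\), one has \((1-P_i)f=0\), and the bound follows from
\[
(1-P_i(z))f(z+h)=\bigl(P_i(z+h)-P_i(z)\bigr)f(z+h).
\]
Insert \(\sum_{i>k+3}\chi_i^2\) on the left of \(r\), and split
\(r=P_ir+(1-P_i)r\).  For the first part use \eqref{eq:empty} and
\(\|r\,b(D)\|_2\le C2^{km/2}\|r\|_2\).  For the second, insert
\(\sum\chi_j^2\) on the right and use Proposition \ref{prop:pair}.  This
gives
\[
\cO_k\le C\sum_{i>k}2^{k-i}\eps_k\cZ_i^{1/2}
+C\sum_{j\le k+3<i}2^{(k-i)m/2}\,2^{(j-k)(m/2-1)}
(\eps_i+\eps_k)(\cZ_i+\cZ_j)^{1/2}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:eps} finish the proof.
\end{proof}

\subsection{Decomposition of the energy}

\begin{proposition}
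\label{prop:coercive}
One has \(\cX[h]\ge\cZ/20-C\cG\).
\end{proposition}

\begin{proof}
Put \(F_j^+=\overline a_{j+J+1}-\overline a_{j+J}\) and
\(F_j^-=\underline a_{j-J}-\underline a_{j-J-1}\).  Both are nonnegative, and
telescoping gives
\[
h=\sum_j\bigl(\chi_j^2h_j-F_j^+\varphi_j^2-F_j^-\psi_{j-1}^2\bigr).
\]
On the support of the second symbol, \(h<0\).  By Lemma \ref{lem:reorder},
\[
\cX[-F_j^+\varphi_j^2]
=\Tr\bigl(\varphi_jF_j^+\varphi_j(1-\gamma)\bigr)+O(\delta_j)\ge-C\delta_j .
\]

On the support of the third symbol, \(h>0\).  With \(b=1-\psi_{j-1}\), we
have
\[
\re(F_j^-\psi_{j-1}^2)-\psi_{j-1}F_j^-\psi_{j-1}=\re(F_j^-b^2)-bF_j^-b,
\]
so Lemma \ref{lem:reorder} applies again.  Moreover,
\(F_j^-\le2\cdot4^{j-J}\), and \(F_j^-P_i=F_j^-\) for \(i\ge j-1\).  Hence,
by \eqref{eq:empty},
\begin{align*}
\cX[F_j^-\psi_{j-1}^2]
&\le2\cdot4^{j-J}
\Bigl(\sum_{i\ge j-1}\|P_i\chi_i^2\psi_{j-1}\gamma^{1/2}\|_2\Bigr)^2
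+C\delta_j\\
&\le20\cdot4^{-J}\Bigl(\sum_{i\ge j-1}2^{j-i}\cZ_i^{1/2}\Bigr)^2+C\delta_j .
\end{align*}
Summed over \(j\), the first term is at most \(320\cdot4^{-J}\cZ\).  We fix
\(J=6\), which makes this at most \(\cZ/10\).  Since
\(\sum\cX_j=\cZ/5-C_1\sum\delta_j\), we obtain
\[
\cX[h]\ge\frac{\cZ}{10}-C\sum_j\delta_j .
\]
Lemma \ref{lem:errors} and Young's inequality give the claim.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Let \(W=B-A\).  Since \(\cN_1(A)=\varrho_A\),
\[
\Tr W\gamma-\langle W,\varrho_A\rangle
=\sum_{i,j}\Lambda(W,\chi_i^2\otimes\chi_j^2).
\]
By symmetry it suffices to consider \(j\le i\).  For \(\eta>0\), let
\(W_j=W\mathbf 1_{\{|W|>\eta4^j\}}\) and
\[
w_j=2^{j(m/2-1)}\bigl(\|(1-P_j)W\|_2+\|W_j\|_2\bigr).
\]
Summing geometric series and using \eqref{eq:gap}, we find
\[
\sum_jw_j^2\le C_\eta\int\tr\bigl(A^{p-2}W^2+|W|^p\bigr)\le C_\eta\cB(B,A).
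\]

Split \(W=(1-P_i)W+P_iW\).  The second part has classical value zero, because
\(\cN_{\chi_i^2\otimes\chi_j^2}(A)P_i=0\).  Write it as
\[
P_iW=P_i\bigl(W(1-P_j)+W_jP_j\bigr)+P_i(W-W_j)P_j .
\]
Apply Proposition \ref{prop:pair} to \((1-P_i)W\).  For the first term in the
last display, use \eqref{eq:empty} on the left and \(\gamma\le1\) on the
right.  For the second, use \eqref{eq:empty} on both sides and
\(|W-W_j|\le\eta4^j\).  The result is
\[
|\Lambda(W,\chi_i^2\otimes\chi_j^2)|
\le C2^{j-i}\Bigl(w_i(\cZ_i+\cZ_j)^{1/2}+w_j\cZ_i^{1/2}
+\eta\,\cZ_i^{1/2}\cZ_j^{1/2}\Bigr).
\]
For a sufficiently small \(\eta\), summation gives
\[
\Tr W\gamma\le\langle W,\varrho_A\rangle+\frac{\cZ}{20}+C\cB(B,A).
\]
Combine this with \eqref{eq:total} and Proposition \ref{prop:coercive}.  Then
\begin{align*}
\Tr(-\Delta-B)\gamma
&\ge-\cP(A)-\langle B-A,\varrho_A\rangle-C\cB(B,A)-C\cG\\
&\ge-\cP(B)-C\cB(B,A)-C\cG,
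\end{align*}
by convexity of \(\cP\).  No constant depends on \(\mathcal H\) or on the
period.  In view of \eqref{eq:gap}, this proves Theorem \ref{thm:weyl}, and
with it Theorem \ref{thm:main}.
\end{proof}

\section{Consequences}
\label{sec:consequences}

\begin{corollary}[A P\'olya bound with a potential]
Let \(\Omega\subset\R^2\) satisfy the Dirichlet P\'olya inequality; for
example, \(\Omega\) may be any bounded simply connected domain \cite{TW1}.
Let \(d\ge d_0\) and \(0\le V\in L^{1+d/2}(\R^d)\).  Then the number of
negative eigenvalues of the Dirichlet operator \(-\Delta-V\) on
\(\Omega\times\R^d\) is at most its Weyl term
\(\Lcl_{0,d+2}|\Omega|\int V^{1+d/2}\).
\end{corollary}

\begin{proof}
Each negative eigenvalue \(E_j\) of the operator on \(\R^d\) produces at most
\(|\Omega||E_j|/(4\pi)\) negative eigenvalues on the product.  Sum over \(j\)
using Corollary \ref{cor:LT}, and note that
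\(\Lcl_{1,d}=4\pi\Lcl_{0,d+2}\).
\end{proof}

\begin{corollary}[Li--Yau inequality with a remainder]
If \(d\ge d_0\) and \(\Omega\subset\R^d\) is open and of finite measure, then
its Dirichlet eigenvalues satisfy
\[
\frac1k\sum_{j=1}^k\lambda_j(\Omega)
\ge\frac d{d+2}\,\frac{4\pi^2k^{2/d}}{(\omega_d|\Omega|)^{2/d}}
+c_0\lambda_1(\Omega)
\qquad(k\ge1).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the first \(k\) eigenfunctions.  Jensen's
inequality bounds \(\int\cT(\rho)\) from below.  Since
\(\sqrt\rho\in H_0^1(\Omega)\), we also have
\(I(\rho)\ge k\lambda_1(\Omega)\).
\end{proof}

\end{document}
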